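\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\bF}{{\mathbb{F}}}
\newcommand{\bN}{{\mathbb{N}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\bE}{{\mathbb{E}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cV}{{\mathcal{V}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\N}{{\mathcal{N}}}
\newcommand{\R}{{\mathcal{R}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\sgn}{{\rm sgn}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Kazhdan groups acting on noncommutative $L_p$ for $p<2$}
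\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $0<p<2$, some group with Kazhdan's property (T)
acts by affine isometries, with unbounded orbits, on the $L_p$-space of
the hyperfinite II$_1$ factor. This answers a question of Mimura: the
fixed point theorem of Bader, Furman, Gelander and Monod has no
noncommutative analogue. We also compute the exponent above which our
groups have fixed points on noncommutative $L_p$. These exponents are
dense in $[1,2]$.
\end{abstract}
\maketitle

\section{Introduction}

Estimates for the functional calculus are the main tool for comparing
noncommutative $L_p$-spaces with different exponents. For fractional
powers of positive operators they go back to Birman, Koplienko and
Solomjak \cite{BKS} and to Ando \cite{And}. After a qualitative result
of Raynaud \cite{Ray} and the case $p\geq 1$ \cite{Ri1}, Ricard
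\cite{Ri2} proved that for $0<\theta<1$, $0<p\leq\infty$ and selfadjoint
$x,y$ in any noncommutative $L_p$-space,
\begin{equation}\label{holder}
\big\|\sgn(x)|x|^\theta-\sgn(y)|y|^\theta\big\|_{p/\theta}
\leq C_{p,\theta}\|x-y\|_p^\theta .
\end{equation}
For $p<2$ and $\theta=p/2$, this says that the Mazur map from $L_p$ to
the Hilbert space $L_2$ is as regular as in the commutative case. One
may then hope that the rigidity properties of Hilbert spaces pass to all
these spaces. The present paper examines this for Kazhdan's property (T).

A countable group has property (T), or is a Kazhdan group, if and only if
each of its affine isometric actions on a Hilbert space has a fixed point
\cite{BHV}. For commutative $L_p$-spaces, Bader, Furman, Gelander and
Monod \cite{BFGM} drew two consequences from it. The first is linear:
isometric representations on $L_p$, $1<p<\infty$, have a spectral gap.
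The second is affine: for $p\leq 2$, every affine isometric action on
$L_p$ has bounded orbits. Such an action has a fixed point if
$1<p\leq 2$, and also if $p=1$ by \cite{BGM}. More recently, Marrakchi
and de la Salle \cite{MS} showed that any group with an unbounded action
on some $L_p$ has one on some $L_r$ for every $r\geq p$.

The linear statement rests on the Mazur map, and Olivier \cite{Oli}
extended it to all von Neumann algebras. The affine one uses that
$\|x-y\|_p^p$ is a kernel of negative type, which is false for Schatten
classes when $p<2$. Nevertheless, several noncommutative fixed point
theorems are known. They concern higher rank groups \cite{Oli} and
universal lattices \cite{Mim}. For an arbitrary Kazhdan group, two cases
are settled in \cite{MS}: Schatten classes with $1<p\leq2$, and actions
with $p\geq 2$ whose linear part comes from automorphisms preserving a
faithful normal state. Mimura asked whether a Kazhdan group can act with
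unbounded orbits on a noncommutative $L_p$-space for $p<2$. The question
is recorded in the introduction of \cite{MS}, and as far as we know it
has remained open.

We prove that this happens for every $0<p<2$, and already for the
hyperfinite II$_1$ factor $\R$ with a linear part given by automorphisms.
More precisely, let $m<n<m^2$ be integers and $q=\log n/\log m$. Theorem
\ref{main} gives an explicit finitely generated group which has a fixed
point on every noncommutative $L_r$-space for $q<r\leq 2$, and which acts
with unbounded orbits on $L_p(\R)$ for every $0<p<q$. So the fixed point
properties for noncommutative $L_p$, $1\leq p\leq 2$, are pairwise
distinct, whereas their commutative versions are all equivalent to (T).
The theorem of Marrakchi and de la Salle fails as well. Our cocycle is
not even a coboundary among measurable operators, in contrast with the
theorem of Schmidt \cite{Sch} and Zimmer \cite{Zim} on real cocycles of
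probability preserving actions of Kazhdan groups.

The idea is as follows. In a Schatten class $S_q$, arranging $K$ copies of
an operator in a column, in a row or along the diagonal multiplies its
norm by $K^{1/2}$, $K^{1/2}$ or $K^{1/q}$. We consider an abelian group
$A$, generated by the translates of an element $\xi$, in which these three
operations give integer multiples of $\xi$. Operators can satisfy these
relations, but small scalar random variables cannot. Indeed, for them the
first two relations force a fourth moment bound, and then the diagonal
also costs $K^{1/2}$. This gives property (T) for a semidirect product
$A\rtimes\Lambda$, in which $A$ still acts by translations on $L_p(\R)$.

The group $\Lambda$ is introduced in Section 2, and Section 3 contains the
fixed point theorem. In Section 4 we realize $A$ in a semi-finite algebra
and then move to $\R$. The last section explains what \eqref{holder} does
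give for cocycles, and treats exponents $q>2$. It follows that $p=2$ is
the only exponent for which (T) forces bounded orbits.

Several ingredients are borrowed. The study of semidirect products through
invariant measures on the dual group is classical, see \cite{Bur,CT}.
Property (T) for elementary groups is due to Ershov and Jaikin-Zapirain
\cite{EJ}, and such groups over Leavitt algebras are a known source of
self-similar Kazhdan groups. Lemma \ref{angle} is the angle argument of
\cite{DJ,EJ}, in the Banach space form of Oppenheim \cite{Opp}. Lemma
\ref{mean} is a version of de Finetti's theorem, and Proposition \ref{gap}
is inspired by Aldous's description of rotatable arrays \cite{Ald}.
Martingale estimates for the growth of cocycles appear in \cite{NP}. The
passage to $\R$ follows Junge's idea of noncommutative stable variables
\cite{Jun}.

We refer to \cite{PX} for noncommutative $L_p$-spaces, and $\M$ stands for
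an arbitrary von Neumann algebra. By an \emph{action} of a group on
$Y=L_r(\M)$ we mean $g\cdot y=\pi(g)y+b(g)$, where $\pi$ is a
representation by complex linear isometries and $b$ is a cocycle, that is
$b(gh)=b(g)+\pi(g)b(h)$. For $1<r<\infty$, the space $Y$ is uniformly
convex and uniformly smooth, with type $\min\{r,2\}$ and cotype
$\max\{r,2\}$. If $1<r\leq 2$, we have \cite{BCL,RX}
\begin{equation}\label{bcl}
\|x\|^2+(r-1)\|y\|^2\leq\tfrac12\big(\|x+y\|^2+\|x-y\|^2\big).
\end{equation}
Let a group $\Delta$ act linearly on $Y$, with $1<r<\infty$. By the
Alaoglu--Birkhoff theorem, the closed convex hull of the orbit of $y$
contains a unique fixed point $P_\Delta y$. The map $P_\Delta$ is a
contractive linear projection, $P_\Delta\pi(g)=P_\Delta$ for
$g\in\Delta$, and $P_\Delta$ commutes with every bounded operator that
commutes with $\pi(\Delta)$.

\section{Elementary groups}

Fix integers $n>m\geq 2$ with $n\neq m^2$, and define $q>1$ by $m^q=n$. We
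write $r^*=\max\{r,r/(r-1)\}$, and we fix a prime $\ell\geq 400^{q^*}$.

Let $X=\bN\times\bN$, where $0\in\bN$. For $1\leq i\leq 4$ and
$1\leq j\leq n$, consider the injections of $X$
$$c_i(k,l)=(4k+i-1,l),\qquad d_j(k,l)=(k,nl+j-1).$$
We use the same letters for their matrices, with entries $0$ and $1$, and
$*$ denotes transposition. Over any field,
$c_i^*c_{i'}=\delta_{i,i'}$ and $d_j^*d_{j'}=\delta_{j,j'}$. Let $\cL$ be
the $\bF_\ell$-algebra generated by the $c_i,d_j,c_i^*,d_j^*$, acting on
the space $\bF_\ell^{(X)}$ of finitely supported functions. Let
$\Gamma\subset GL_3(\cL)$ be the group generated by the elementary
matrices $e_{kl}(a)$, $k\neq l$, $a\in\cL$, and put
$$\Lambda=\Gamma\times\Gamma.$$

The group $\Gamma$ acts on the columns $\cL^3$, and this action commutes
with right multiplication by $\cL$. We denote the basis columns by
$\eps_1,\eps_2,\eps_3$, and the orbit of $\eps_1$ by $\cF$. A family of
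columns $(w_k)$ is called \emph{orthonormal} if their third coordinates
vanish and $w_k^*w_l=\delta_{k,l}$. With $s_k=c_1^kc_2$, our model is
$$v_k=\eps_1s_k\ \ (k\textrm{ odd}),\qquad
v_k=\eps_2s_k\ \ (k\textrm{ even}),\qquad k\geq 1.$$

\begin{lemma}\label{trans}
If $(w_k)_{k\leq K}$ and $(w'_k)_{k\leq K}$ are orthonormal, there is
$g\in\Gamma$ with $gw_k=w_k'$ for all $k\leq K$.
\end{lemma}

\begin{proof}
Put $z_k=\eps_3s_k$ and $T=\sum_k z_kw_k^*$. The nonzero entries of $T$
are in positions $(3,1)$ and $(3,2)$, so $1+T$ and $1-T^*$ belong to
$\Gamma$. We have $(1+T)w_k=w_k+z_k$ and $(1-T^*)(w_k+z_k)=z_k$. Hence
both families can be sent to $(z_k)$.
\end{proof}

In particular $\cF$ contains every member of an orthonormal family. It is
therefore stable under $v\mapsto -v$, $v\mapsto vc_i$ and $v\mapsto vd_j$.

\begin{lemma}\label{angle}
The group $\Gamma$ is finitely generated. If $r$ lies between $2$ and $q$,
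endpoints included, every action of $\Gamma$ or $\Lambda$ on $L_r(\M)$ has
a fixed point.
\end{lemma}

\begin{proof}
Let $V\subset\cL$ be the linear span of $1$ and of the generators of
$\cL$. Consider the finite groups
$$H_1=e_{12}(\bF_\ell),\qquad H_2=e_{23}(\bF_\ell),\qquad H_3=e_{31}(V).$$
The group they generate contains $SL_3(\bF_\ell)$, hence every
$e_{kl}(V)$. Taking commutators, we see that it is $\Gamma$.

For $i\neq j$, the group $H_{ij}$ generated by $H_i$ and $H_j$ is a finite
group of Heisenberg type. One of $H_i,H_j$ is a copy of $\bF_\ell$, the
other is a vector space $W$, and the commutators $[t,a]=\pm ta$ form a
central copy of $W$. Let $\mu_i,\mu_j,\mu_{ij}$ be the uniform probability
measures on these groups and $\mu=\mu_i*\mu_j-\mu_{ij}$. We claim that
$\|\sigma(\mu)\|\leq\ell^{-1/2}$ for every irreducible unitary
representation $\sigma$ of $H_{ij}$. If the commutators act trivially, then
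$\sigma(\mu)=0$. Otherwise they act by a nontrivial character $\omega$, and
$\sigma(\mu_{ij})=0$. A nonzero $t\in\bF_\ell$ then sends the $W$-fixed
vectors to eigenvectors of $W$ for the nontrivial character
$a\mapsto\omega(\pm ta)$. So the projections $P,P'$ onto the fixed vectors
of $W$ and of $\bF_\ell$ satisfy $PP'P=\ell^{-1}P$, and the claim follows.

Let $Y=L_r(\M)$. Convolution by $\mu$ has norm at most $\ell^{-1/2}$ on
$\ell_2(H_{ij};L_2(\M))$, and at most $2$ with values in any Banach space.
By complex interpolation, its norm on $\ell_2(H_{ij};Y)$ is at most
$2\ell^{-1/r^*}\leq\eta$, where $\eta=1/200$. For an isometric
representation $\pi$ on $Y$, the map $y\mapsto(\pi(g^{-1})y)_{g\in H_{ij}}$
intertwines $\pi(\mu)$ with this convolution. Thus $\|\pi(\mu)\|\leq\eta$.

Now consider an action of $\Gamma$ on $Y$. Let $M_i$ and $M_{ij}$ be the
affine contractions obtained by averaging over $H_i$ and $H_{ij}$, and let
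$D(y)=\max_i\|y-M_iy\|$. Taking $M_{ij}y$ as the origin, we get
$\|M_iM_jy-M_{ij}y\|\leq\eta\|y-M_{ij}y\|$. Since
$\|y-M_iM_jy\|\leq 2D(y)$, it follows that $\|y-M_{ij}y\|\leq 4D(y)$, and
$$\|M_iM_jy-M_jM_iy\|\leq 8\eta D(y).$$
We also have $D(M_iy)\leq 3D(y)$. Put $u=M_2M_3y$ and $y'=M_1u$. Then
$M_1y'=y'$ and
\begin{align*}
\|M_2y'-y'\|&=\|M_2M_1u-M_1M_2u\|\leq 72\eta D(y),\\
\|M_3y'-y'\|&\leq\|M_3M_1u-M_1M_3u\|+\|M_3u-u\|\leq(72+24)\eta D(y).
\end{align*}
So $D(y')\leq D(y)/2$, while $\|y'-y\|\leq 3D(y)$. The iterates of
$y\mapsto y'$ converge to a $\Gamma$-fixed point in the closed convex hull
of the orbit of $y$. For $\Lambda$, apply this to one factor and then to
the other.
\end{proof}

\begin{defi}
Let a group $\Delta$ act on a set. A sequence $(\eta_k)_{k\geq1}$ in this
set is $\Delta$-independent if
\begin{enumerate}[\rm (a)]
\item for all $K$ and all distinct indices $i_1,\dots,i_K$, there is
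$g\in\Delta$ with $g\eta_k=\eta_{i_k}$ for $k\leq K$;
\item $\Delta$ is generated by elements that fix either all the odd terms
or all the even terms of the sequence.
\end{enumerate}
\end{defi}

The sequence $(v_k)$ is $\Gamma$-independent. Indeed (a) follows from Lemma
\ref{trans}, and $e_{kl}(a)$ fixes the odd terms if $l\neq1$ and the even
terms if $l\neq 2$. Independence is clearly preserved by equivariant maps.

\begin{lemma}\label{mean}
Let $1<r<\infty$ and $s=\min\{r,2\}$. Assume that $\Delta$ acts linearly on
$L_r(\M)$ and that $(y_k)$ is a $\Delta$-independent sequence in this
space. For every set $I$ of $K$ indices,
$$\Big\|\frac1K\sum_{k\in I}y_k-P_\Delta y_1\Big\|\leq C_rK^{1/s-1}\|y_1\|.$$
\end{lemma}

\begin{proof}
Write $\bar y_I$ for the mean over $I$. Let $I=\{i_1,\dots,i_K\}$ and
$I'=\{i'_1,\dots,i'_K\}$ be disjoint. By (a), the norm of
$\sum_k\pm(y_{i_k}-y_{i'_k})$ does not depend on the signs. Type $s$ gives
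$$\|\bar y_I-\bar y_{I'}\|\leq C_rK^{1/s-1}\|y_1\|.$$
By convexity, this remains true for any finite $I'$ disjoint from $I$ with
at least $K$ elements. Let $y'$ be a weak cluster point of the means of the
first $L$ odd terms as $L\to\infty$, and define $y''$ likewise with the
even terms. The same bound holds for $\bar y_I-y'$ and $\bar y_I-y''$. As
$K$ is arbitrary, $y'=y''$, and this vector is $\Delta$-fixed by (b).
Finally $P_\Delta y_k=P_\Delta y_1$ for all $k$, so
$y'=P_\Delta y'=P_\Delta y_1$.
\end{proof}

\begin{cor}\label{finetti}
Let $\Delta$ act on a probability space, preserving the measure, and let
$E$ be the conditional expectation onto the invariant functions. If $(f_k)$
is a $\Delta$-independent sequence of bounded functions, then
$E(f_1\cdots f_j)=(Ef_1)^j$ for all $j$.
\end{cor}

\begin{proof}
The means $S_K=\frac1K\sum_{k\leq K}f_k$ are uniformly bounded and tend to
$Ef_1$ in $L_2$, so $E(S_K^j)\to(Ef_1)^j$. Expanding the power and using
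(a), we get $E(S_K^j)=E(f_1\cdots f_j)+O(1/K)$.
\end{proof}

\section{The fixed point property}

In this section and the next one, we assume that $m<n<m^2$, that is
$1<q<2$. Let $A$ be the abelian group with generators $[v,w]$, for
$v,w\in\cF$, and relations
\begin{equation}\label{rel}
\begin{gathered}
{}[-v,w]=[v,-w]=-[v,w],\\
2[v,w]=\sum_{i=1}^4[vc_i,w]=\sum_{i=1}^4[v,wc_i],\qquad
m[v,w]=\sum_{j=1}^n[vd_j,wd_j].
\end{gathered}
\end{equation}
The group $\Lambda$ acts on $A$ by $(g,h)[v,w]=[gv,hw]$, and we set
$$G=A\rtimes\Lambda,\qquad \xi_{k,l}=[v_k,v_l],\qquad\xi=\xi_{1,1}.$$
All the generators of $A$ are in the $\Lambda$-orbit of $\xi$. So $G$ is
generated by $\Lambda$ and $\xi$, and it is finitely generated. We keep the
additive notation in $A$. Here is our main result.

\begin{thm}\label{main}
Let $m<n<m^2$ and $q=\log n/\log m$.
\begin{enumerate}[\rm (i)]
\item For $q<r\leq 2$ and any von Neumann algebra $\M$, every action of $G$
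on $L_r(\M)$ has a fixed point. In particular $G$ has property {\rm (T)}.
\item There are an action $\alpha$ of $G$ by automorphisms of the
hyperfinite {\rm II}$_1$ factor $\R$ and an $\alpha$-cocycle
$b:G\to\bigcap_{p<q}L_p(\R)^{sa}$ such that $\alpha$ is trivial on $A$ and
$b(\xi)\neq0$.
\end{enumerate}
\end{thm}

In (ii) we have $b(k\xi)=kb(\xi)$ for $k\in\bZ$. So the action
$g\cdot y=\alpha_g(y)+b(g)$ on $L_p(\R)$ has unbounded orbits for every
$0<p<q$. Moreover $b$ is not a coboundary in the algebra $L_0(\R)$ of
measurable operators, since coboundaries vanish on $A$.

The numbers $\log n/\log m$ are dense in $[1,2]$. Besides, every countable
Kazhdan group is a quotient of a torsion-free hyperbolic Kazhdan group
\cite{Cor}. Hence we obtain:

\begin{cor}\label{answer}
For every $0<p<2$, there is a torsion-free hyperbolic group with property
{\rm (T)} which acts on $L_p(\R)$ with unbounded orbits. If
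$1\leq p<r\leq2$, there is a Kazhdan group which acts on $L_p(\R)$ with
unbounded orbits and has a fixed point on every $L_r(\M)$.
\end{cor}

Part (ii) is postponed to the next section. For part (i), note that the
sequences $(\xi_{k,1})$, $(\xi_{1,k})$ and $(\xi_{k,k})$ are independent for
$\Gamma\times1$, $1\times\Gamma$ and $\Lambda$ respectively. We write
$a\sim_\Delta a'$ when $a$ and $a'$ are in the same $\Delta$-orbit.
Iterating \eqref{rel} and using Lemma \ref{trans}, we get for all $j\geq 0$
\begin{equation}\label{orb}
2^j\xi\sim_{\Gamma\times1}\sum_{k=1}^{4^j}\xi_{k,1},\qquad
2^j\xi\sim_{1\times\Gamma}\sum_{k=1}^{4^j}\xi_{1,k},\qquad
m^j\xi\sim_{\Lambda}\sum_{k=1}^{n^j}\xi_{k,k}.
\end{equation}
We also have $-\xi\sim_\Delta\xi$ for each of these three groups.

Let $\hat A$ be the compact dual group of $A$. For $a\in A$, denote by
$\hat a$ the function $\chi\mapsto\chi(a)$ on $\hat A$. The next estimate
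is the key to property (T).

\begin{prop}\label{gap}
Every $\Lambda$-invariant probability measure $\nu$ on $\hat A$ satisfies
$$\nu\big(\hat A\setminus\{1\}\big)\leq m^4\int|1-\hat\xi|^2\,d\nu.$$
\end{prop}

\begin{proof}
Let $E_1,E_2,E$ be the conditional expectations onto the functions invariant
under $\Gamma\times1$, $1\times\Gamma$ and $\Lambda$. The two factors
commute, so $E=E_2E_1$. Put $Z=\hat\xi$ and $U=|1-Z|^2=2-Z-\bar Z$. As
$-\xi$ is in the orbit of $\xi$, the functions $E_1Z$, $E_2Z$ and $EZ$ are
real, with values in $[-1,1]$. Corollary \ref{finetti} and \eqref{orb} give
$$E_1(Z^2)=(E_1Z)^4,\qquad E_2(Z^2)=(E_2Z)^4,\qquad E(Z^m)=(EZ)^n.$$

We first bound the second moment of $U$. We have
$U^2=6-4(Z+\bar Z)+Z^2+\bar Z^2$. So for $i=1,2$, with $z=E_iZ$,
\begin{equation}\label{four}
E_i(U^2)=6-8z+2z^4=2(1-z)^2(z^2+2z+3)\leq12(1-z)^2=3(E_iU)^2.
\end{equation}
Consider the set of functions $0\leq f\leq 4$ such that
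$(E_2f^2)^{1/2}\leq\sqrt3\,E_2f$. It is closed in $L_2(\nu)$, convex by the
conditional Minkowski inequality, and invariant under $\Gamma\times1$. It
contains $U$ by \eqref{four}, so it contains $E_1U$. With $u=EU$, we deduce
$$E(U^2)=E_2E_1(U^2)\leq3E_2\big((E_1U)^2\big)\leq9(E_2E_1U)^2=9u^2.$$

We now use the third relation. Since $1-z^n\leq n(1-z)$ on $[-1,1]$,
$$E|1-Z^m|^2=2\big(1-(EZ)^n\big)\leq nu.$$
On the other hand,
$$\Big|\sum_{k=0}^{m-1}Z^k\Big|^2
=m^2-\frac12\sum_{k,l=0}^{m-1}|1-Z^{k-l}|^2
\geq m^2-\frac U2\sum_{k,l=0}^{m-1}(k-l)^2\geq m^2-\frac{m^4}{12}U.$$
Multiplying by $U$ and applying $E$, we get
$E|1-Z^m|^2\geq m^2u-\frac34m^4u^2$. As $n\leq m^2-1$, it follows that
$u\leq m^4u^2$. So almost everywhere, either $u=0$ or $u\geq m^{-4}$.

On the invariant set $\{u=0\}$ we have $Z=1$ almost everywhere. By
invariance, almost every character in this set is trivial on the orbit of
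$\xi$, hence on $A$. Therefore
$\nu(\hat A\setminus\{1\})\leq\nu(u>0)\leq m^4\int u\,d\nu=m^4\int U\,d\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm (i)}]
Let $G$ act on $Y=L_r(\M)$, with linear part $\pi$ and cocycle $b$. By Lemma
\ref{angle}, we may assume that $\Lambda$ fixes $0$. Then
$b(\lambda a)=\pi(\lambda)b(a)$ for $\lambda\in\Lambda$ and $a\in A$, so
$\|b\|$ is subadditive and $\Lambda$-invariant on $A$.

We begin with $r=2$. The function $\psi=\|b\|^2$ is conditionally of negative
type on $A$. By the theorems of Schoenberg and Bochner, for each $t>0$ there
is a $\Lambda$-invariant probability measure $\nu$ on $\hat A$ with
$\int\hat a\,d\nu=e^{-t\psi(a)}$. Proposition \ref{gap} gives
$$2\big(1-e^{-t\psi(a)}\big)=\int|1-\hat a|^2d\nu
\leq4\nu\big(\hat A\setminus\{1\}\big)\leq8m^4\big(1-e^{-t\psi(\xi)}\big).$$
Letting $t\to0$, we get $\psi(a)\leq4m^4\psi(\xi)$ for all $a\in A$. The
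orbit of $0$ is bounded, so there is a fixed point. Thus $G$ has property
(T).

\smallskip

From now on $q<r<2$. Constants $C$ may depend on the action, and may change
from line to line. Since $A$ is abelian,
\begin{equation}\label{comm}
(\pi(a)-1)b(a')=(\pi(a')-1)b(a),\qquad a,a'\in A.
\end{equation}

\medskip

{\noindent\it Step 1:} We may assume that $P_\Lambda b(\xi)=0$.

\smallskip

The map $P_Gb$ is a homomorphism from $G$ to a vector space, so it vanishes
by property (T). Hence the action preserves $Y'=\ker P_G$. Olivier's theorem
\cite{Oli} states that for a Kazhdan group acting linearly on $L_r(\M)$,
$1<r<\infty$, there are no almost invariant vectors in $Y'$. As $\Lambda$ and
$\xi$ generate $G$, there is $\kappa>0$ with
$\|\pi(\xi)y-y\|\geq\kappa\|y\|$ on the space $Y_0$ of $\Lambda$-fixed vectors
of $Y'$. By uniform convexity, the affine map
$$y\mapsto P_\Lambda\Big(\frac{y+\xi\cdot y}2\Big)$$
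is a strict contraction of $Y_0$. We take its fixed point as the new origin.

\medskip

{\noindent\it Step 2:} If $k\neq k'$ and $l\neq l'$, then $\pi(\xi_{k,l})$
fixes $b(\xi_{k',l'})$.

\smallskip

Put $y=b(\xi)$ and $z_k=\pi(\xi_{k,k})y$ for $k\geq2$. By \eqref{comm},
$z_k-y=(\pi(\xi)-1)b(\xi_{k,k})$. By Lemma \ref{mean} and Step 1, the means of
$z_2,\dots,z_K$ tend to $y$. Some element of $\Lambda$ fixes $\xi$ and sends
$\xi_{2,2}$ to $\xi_{k,k}$, so $\|y+z_k\|$ does not depend on $k$. It follows
that $\|y+z_2\|\geq2\|y\|$. Since $\|z_2\|=\|y\|$, strict convexity gives
$z_2=y$. The general case follows from Lemma \ref{trans}.

\medskip

{\noindent\it Step 3:} For all integers $t\geq1$, we have
$\|b(t\xi)\|\leq Ct^{q/r}$.

\smallskip

By Step 2, $b(\sum_{k\leq K}\xi_{k,k})=\sum_{k\leq K}b(\xi_{k,k})$. This
vector has norm at most $CK^{1/r}$ by Lemma \ref{mean} and Step 1. So
\eqref{orb} gives $\|b(m^j\xi)\|\leq Cn^{j/r}=Cm^{jq/r}$. It remains to expand
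$t$ in base $m$.

\medskip

{\noindent\it Step 4:} Let $A_1$ and $A_2$ be the subgroups of $A$ generated
by $\{\xi_{k,1}\}_{k\geq2}$ and $\{\xi_{1,l}\}_{l\geq2}$. Then
$P_{A_1}b(\xi)=P_{A_2}b(\xi)=0$.

\smallskip

Let $K=4^j$ and let $\delta$ be uniformly distributed on $\{0,1\}^K$. Define
$$F(\delta)=b\Big(\sum_{k=1}^K\delta_k\xi_{k,1}\Big),\qquad
F_i=\bE\big[(2\delta_i-1)F(\delta)\big]
=\frac12\,\bE\,\pi\Big(\sum_{k\neq i}\delta_k\xi_{k,1}\Big)b(\xi_{i,1}).$$
By independence, all the $F_i$ have the same norm. Moreover
$P_{A_1}F_1=\frac12P_{A_1}b(\xi)$. Applying \eqref{bcl} to each step of the
martingale $\bE[F\,|\,\delta_1,\dots,\delta_i]$, and then Jensen's inequality,
we get
$$\frac{r-1}4\,4^j\,\|P_{A_1}b(\xi)\|^2\leq(r-1)\sum_{i=1}^K\|F_i\|^2
\leq\bE\|F(\delta)\|^2.$$
The argument of $b$ in $F(\delta)$ is a sum of at most $4^j$ distinct
$\xi_{k,1}$. Expanding their number in base $4$ and using \eqref{orb} and Step
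3, we find
$$\|F(\delta)\|\leq3\sum_{i=0}^j\|b(2^i\xi)\|\leq C2^{jq/r}.$$
Since $q<r$, letting $j\to\infty$ gives $P_{A_1}b(\xi)=0$. The case of $A_2$ is
symmetric.

\medskip

{\noindent\it Step 5:} We have $b(\xi)=0$.

\smallskip

For $k,l\geq2$, \eqref{comm} and Step 2 give
$$(\pi(\xi_{k,1})-1)(\pi(\xi_{1,l})-1)b(\xi)
=(\pi(\xi)-1)(\pi(\xi_{k,1})-1)b(\xi_{1,l})=0.$$
So $(\pi(\xi_{1,l})-1)b(\xi)$ is fixed by $A_1$. It is therefore equal to
$(\pi(\xi_{1,l})-1)P_{A_1}b(\xi)=0$. Thus $b(\xi)$ is fixed by $A_2$, and
$b(\xi)=P_{A_2}b(\xi)=0$. The origin is fixed by $\Lambda$ and $\xi$, hence by
$G$.
\end{proof}

\section{An unbounded cocycle in the hyperfinite factor}

We first solve the relations \eqref{rel} in the hyperfinite II$_\infty$ factor
$(\N,\tau)$, acting on a separable Hilbert space $\mathcal K$.

Choose orthogonal projections $(f_k)_{k\in\bZ}$ in $\N$ with sum $1$ and
$\tau(f_k)=n^k$. Split each $f_{k+1}$ into $n$ projections equivalent to
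$f_k$. Summing the corresponding partial isometries over $k$, we get isometries
$D_1,\dots,D_n\in\N$ with $\sum_jD_jf_kD_j^*=f_{k+1}$, and so
$\sum_jD_jD_j^*=1$. The $\tau$-measurable operator
$x_0=\sum_{k\in\bZ}m^{-k}f_k$ satisfies
\begin{equation}\label{xzero}
\sum_{j=1}^nD_jx_0D_j^*=mx_0.
\end{equation}
Its part with $k<0$ is in $L_p(\N)$ exactly when $p<q$. Its part with $k\geq0$
is in $L_2(\N)$, because $n<m^2$. In particular $x_0\in(L_1+L_2)(\N)$.

\begin{lemma}\label{semi}
There are a homomorphism $\rho$ from $\Gamma$ to the unitary group of $\N$ and
isometries $W_v\in\N$, $v\in\cF$, such that
$$\rho(g)W_v=W_{gv},\qquad W_{-v}=-W_v,\qquad
\sum_{i=1}^4W_{vc_i}=2W_v,\qquad W_{vd_j}=W_vD_j.$$
\end{lemma}

\begin{proof}
The group $\Gamma$ acts linearly on the countable set
$\cV=(\bF_\ell^{(X)})^3$, and each $v\in\cF$ is an injective linear map from
$\bF_\ell^{(X)}$ to $\cV$. Let $(e_x)_{x\in X}$ be the canonical basis. As
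$\ell$ is odd, the formula
$$J_ve_x=\frac1{\sqrt2}\big(\delta_{ve_x}-\delta_{-ve_x}\big)$$
defines an isometry $J_v:\ell_2(X)\to\ell_2(\cV)$. Viewing $c_i$ and $d_j$ as
isometries of $\ell_2(X)$, we have
\begin{equation}\label{jv}
J_{gv}^*J_{gw}=J_v^*J_w,\qquad J_{-v}=-J_v,\qquad J_{vc_i}=J_vc_i,\qquad
J_{vd_j}=J_vd_j.
\end{equation}

Write $c_i=c_i'\otimes1$ and $d_j=1\otimes d_j'$ on
$\ell_2(X)=\ell_2(\bN)\otimes\ell_2(\bN)$. The operator $c'=\frac12\sum_ic_i'$
is an isometry and is not unitary, so it has a sequence of approximately fixed
unit vectors $(\zeta_K)$. Hence there is a state $\omega$ on $B(\ell_2(\bN))$
with $\omega(c')=1$. By Cuntz's uniqueness theorem \cite{Cun},
$d_j'\mapsto D_j$ extends to a $*$-homomorphism on the $C^*$-algebra generated
by the $d_j'$. As $\N$ is injective, it extends further to a unital completely
positive map on $B(\ell_2(\bN))$. Composing with the slice map
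$\omega\otimes{\rm id}$, we obtain a unital completely positive map
$\Phi:B(\ell_2(X))\to\N$ with
$$\Phi\Big(\sum_ic_i\Big)=2,\qquad\Phi(d_j)=D_j.$$

Next we factorize the positive definite kernel $\Phi(J_v^*J_w)$ inside $\N$.
Choose $\beta_v>0$ with $\sum_{v\in\cF}\beta_v<\infty$. The matrix
$T=(\beta_v\beta_w\Phi(J_v^*J_w))_{v,w}$ is a positive element of the factor
$\N\bar\otimes B(\ell_2(\cF))$. Let
$\iota_v:\mathcal K\to\mathcal K\otimes\ell_2(\cF)$ be the coordinate
inclusions. The operators $\beta_v^{-1}T^{1/2}\iota_v$ are isometries, and the
support of $T$ is the projection onto the closed span of their ranges. This
projection is infinite, so there is a partial isometry $S$ in the factor from it
onto $\iota_{\eps_1}\iota_{\eps_1}^*$. The isometries
$W_v=\beta_v^{-1}\iota_{\eps_1}^*ST^{1/2}\iota_v$ belong to $\N$, their ranges
span a dense subspace of $\mathcal K$, and
$$W_v^*W_w=\Phi(J_v^*J_w).$$

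By \eqref{jv}, the formula $\rho(g)W_v=W_{gv}$ defines a unitary representation
of $\Gamma$ on $\mathcal K$. For $y'\in\N'$ we have
$\rho(g)y'W_v=W_{gv}y'=y'\rho(g)W_v$, so $\rho(g)\in\N$. Finally, \eqref{jv}
gives
\begin{align*}
|W_{-v}+W_v|^2&=\Phi\big(|J_{-v}+J_v|^2\big)=0,\\
\Big|\sum_iW_{vc_i}-2W_v\Big|^2&=\Phi\Big(8-2\sum_i(c_i+c_i^*)\Big)=0,\\
|W_{vd_j}-W_vD_j|^2&=2-\Phi(d_j)^*D_j-D_j^*\Phi(d_j)=0.\qedhere
\end{align*}
\end{proof}

By this lemma and \eqref{xzero}, the operators $W_vx_0W_w^*$ satisfy
\eqref{rel}. So there is a homomorphism $\gamma:A\to(L_1+L_2)(\N)$ with
\begin{equation}\label{gamma}
\gamma([v,w])=W_vx_0W_w^*,\qquad\gamma((g,h)a)=\rho(g)\gamma(a)\rho(h)^*.
\end{equation}

To reach a finite algebra, we use a Poisson suspension. The construction is
known in substance, see \cite{Jun}, and \cite{EI} for the underlying character.
We give the details because we need equivariance and hyperfiniteness. We denote
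the trace of $\R$ by $\phi$.

\begin{lemma}\label{poisson}
There are an action $w\mapsto\alpha_w$ of the unitary group of $\N$ by
automorphisms of $\R$ and a real linear map
$\Pi:(L_1+L_2)(\N)^{sa}\to L_1(\R)^{sa}$ such that
$\Pi(wxw^*)=\alpha_w(\Pi(x))$ and, for real $t$,
\begin{equation}\label{levy}
\phi\big(e^{\ii t\Pi(x)}\big)=\exp\tau\big(e^{\ii tx}-1-\ii tx\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\cS$ be the ideal of all $x\in\N$ such that $x=exe$ for some finite
projection $e$, and let $\cU$ be the group of unitaries $u$ with $u-1\in\cS$.
Put $\phi(u)=\exp\tau(u-1)$ on $\cU$. The identity
$$\phi(u^*v)=\overline{\phi(u)}\,\phi(v)\exp\tau\big((u-1)^*(v-1)\big)$$
shows that $\phi$ is positive definite. It is invariant under conjugation by all
unitaries $w\in\N$. So its GNS representation $\lambda$ generates a von Neumann
algebra $\mathcal P$ with a faithful normal tracial state, still denoted by
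$\phi$, and with automorphisms $\alpha_w(\lambda(u))=\lambda(wuw^*)$.

We check that $\mathcal P$ is an injective factor with separable predual. Any
$u\in\cU$ has conjugates $u_1,u_2,\dots$ in $\cU$ such that the $u_k-1$ are
supported by pairwise orthogonal finite projections. By the identity above, the
vectors $\lambda(u_k)-\phi(u)$ are orthogonal in $L_2(\mathcal P)$, so their
means tend to $0$. Hence the center valued trace of $\lambda(u)$ is the scalar
$\phi(u)$, and $\mathcal P$ is a factor. For a finite projection $e$ and a
unitary $u$ of $e\N e$, we have
$$\phi(u+1-e)=\exp(-\tau(e))\sum_{k\geq0}\frac{\tau(u)^k}{k!}.$$
This is the value at $\bigoplus_ku^{\otimes k}$ of a faithful normal tracial
state on $\bigoplus_k(e\N e)^{\bar\otimes k}$. So the algebra generated by these
$\lambda(u+1-e)$ embeds in a finite injective algebra, and it is injective. These
algebras increase with $e$ and generate $\mathcal P$, which is thus injective.
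Finally $u\mapsto\lambda(u)\in L_2(\mathcal P)$ is continuous for the separable
metric $\|u-v\|_1$.

For $x\in\cS^{sa}$, Stone's theorem gives a selfadjoint operator $Q(x)$
affiliated with $\mathcal P$ such that $\lambda(e^{\ii tx})=e^{\ii tQ(x)}$. Its
characteristic function is $\exp\tau(e^{\ii tx}-1)$. So $Q(x)$ has a compound
Poisson law with finite moments and mean $\tau(x)$, and $Q(x)\geq0$ if $x\geq0$.
In particular $\mathcal P$ is infinite dimensional, so $\mathcal P\simeq\R$ by
Connes's theorem \cite{Con}.

Put $\Pi(x)=Q(x)-\tau(x)$. Differentiating
$$\phi\big(e^{\ii sQ(x)}e^{\ii tQ(y)}\big)
=\exp\tau\big(e^{\ii sx}e^{\ii ty}-1\big)$$
in $s$ and $t$ at $0$, we get $\phi(\Pi(x)\Pi(y))=\tau(xy)$. A map that preserves
inner products is linear, so $\Pi$ is a real linear isometry for the
$L_2$-norms. Writing $x=x_+-x_-$, we also get $\|\Pi(x)\|_1\leq2\|x\|_1$. Thus
$\Pi$ extends by continuity to $L_1(\N)^{sa}$ and to $L_2(\N)^{sa}$. The two
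extensions agree on the intersection, because the truncations
$x1_{[1/k,k]}(|x|)$ converge there in both norms. This defines $\Pi$ on the sum,
and it is equivariant by construction. Formula \eqref{levy} holds on $\cS^{sa}$,
and it passes to the limit along the same truncations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm (ii)}]
We apply Lemma \ref{poisson} to the hyperfinite II$_\infty$ factor $M_2(\N)$,
with the trace ${\rm tr}\otimes\tau$. For $a\in A$ and $g,h\in\Gamma$, set
$$\alpha_{(a,(g,h))}=\alpha_{\rho(g)\oplus\rho(h)},\qquad
b(a,(g,h))=\Pi\begin{pmatrix}0&\gamma(a)\\ \gamma(a)^*&0\end{pmatrix}.$$
By \eqref{gamma}, $b$ is additive and $\Lambda$-equivariant on $A$, so it is an
$\alpha$-cocycle on $G$. By \eqref{levy}, each $b([v,w])$ has an infinitely
divisible law with L\'evy measure
$$\sum_{k\in\bZ}n^k\big(\delta_{m^{-k}}+\delta_{-m^{-k}}\big).$$
In particular $b(\xi)\neq0$. An infinitely divisible law has a finite moment of
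order $p$ if and only if $|t|^p1_{|t|>1}$ is integrable for its L\'evy measure
\cite[Section 25]{Sat}. Here this means $\sum_{k<0}n^km^{-kp}<\infty$, that is
$p<q$. Since the $[v,w]$ generate $A$, the cocycle $b$ takes its values in
$L_p(\R)$ for all $p<q$.
\end{proof}

\section{Further comments}

The inequality \eqref{holder} does rule out one kind of counterexample, namely
the cocycles of ergodic actions that are coboundaries in measure. The commutative
version of this argument can be found in \cite{MS}.

\begin{prop}
Let a Kazhdan group act ergodically on a finite von Neumann algebra $(\M,\tau)$
by trace preserving automorphisms $\alpha_g$, and let $0<p<2$. If
$x\in L_0(\M)^{sa}$ and $\alpha_g(x)-x\in L_p(\M)$ for all $g$, then
$x\in L_p(\M)$.
\end{prop}

\begin{proof}
By \cite[Section 3]{Ri2}, \eqref{holder} holds for all selfadjoint
$\tau$-measurable operators whose difference is in $L_p$. So
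$y=\sgn(x)|x|^{p/2}$ satisfies $\alpha_g(y)-y\in L_2(\M)$. By property (T), there
is $z\in L_2(\M)^{sa}$ such that $y-z$ is invariant. By ergodicity $y-z$ is a
scalar, hence $y\in L_2(\M)$.
\end{proof}

At the critical exponent $r=q$, the group $G$ still has an unbounded action.
Consider the sequences
$$y_K=K^{-1/q}\sum_{k=0}^{K-1}m^{-k}\,1_{[n^k,2n^k[}\in\ell_q(\bN).$$
They satisfy $\|y_K\|_q=1$ and $\|\sum_jd_j'y_K-my_K\|_q=m(2/K)^{1/q}$. Viewing
$y_K$ as a diagonal operator, and with $J_v$ and $\zeta_K$ as in the proof of Lemma
\ref{semi}, the formula
$$[v,w]\mapsto\big(J_v(\zeta_K\zeta_K^*\otimes y_K)J_w^*\big)_K$$
defines a nonzero $\Lambda$-equivariant homomorphism from $A$ to an ultrapower of
$S_q(\ell_2(\cV))$. This ultrapower is a noncommutative $L_q$-space \cite{Ray}.
Thus for $0<r\leq2$, all actions of $G$ on noncommutative $L_r$-spaces have
bounded orbits if and only if $r>q$.

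\bigskip

For exponents larger than $2$, a single relation is enough and the unbounded action
is commutative. Assume now that $n>m^2$. Let $A'$ be the abelian group with
generators $[v]$, $v\in\cF$, and relations $[-v]=-[v]$ and $m[v]=\sum_j[vd_j]$. Put
$G'=A'\rtimes\Gamma$.

\begin{prop}\label{above}
Let $n>m^2$ and $q=\log n/\log m$. For $2\leq r<q$, every action of $G'$ on
$L_r(\M)$ has a fixed point. On the other hand, $G'$ acts with unbounded orbits on a
commutative $L_q$-space.
\end{prop}

\begin{proof}
The sequence $\eta_k=[v_k]$ is $\Gamma$-independent. With $\xi=\eta_1$, we have
$m^j\xi\sim_\Gamma\eta_1+\dots+\eta_{n^j}$ and $-\xi\sim_\Gamma\xi$.

Given an invariant probability measure on the dual of $A'$, let $E$ be the
conditional expectation onto the invariant functions and $z=E\hat\xi$. Then $z$ is
real and $E(\hat\xi^m)=z^n$. The inequality $|1-\hat\xi^m|\leq m|1-\hat\xi|$ gives
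$1-z^n\leq m^2(1-z)$. As $n>m^2$, there is $c=c(m,n)>0$ such that almost everywhere
$z=1$ or $z\leq1-c$. This replaces Proposition \ref{gap}, and property (T) follows
as before.

Let $2<r<q$. Steps 1 and 2 in the proof of Theorem \ref{main} (i) apply with $\Gamma$
and $(\eta_k)$ in place of $\Lambda$ and $(\xi_{k,k})$. So we may assume that
$\Gamma$ fixes $0$, that $P_\Gamma b(\xi)=0$, and that $b$ is additive on sums of
distinct $\eta_k$. For $K=n^j$,
$$\Big\|\sum_{k=1}^K\big(b(\eta_k)-b(\eta_{K+k})\big)\Big\|
\leq2\|b(m^j\xi)\|\leq2m^j\|b(\xi)\|.$$
The left hand side is unchanged if signs are inserted. Cotype $r$ then gives
$n^{j/r}\|b(\eta_1)-b(\eta_2)\|\leq Cm^j$. Since $r<q$, all the $b(\eta_k)$ are equal.
By Lemma \ref{mean} they vanish, and $0$ is a fixed point.

Finally, $[v]\mapsto(J_v(e_0\otimes y_K))_K$ defines a nonzero $\Gamma$-equivariant
homomorphism from $A'$ to an ultrapower of $\ell_q(\cV)$, which is a commutative
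$L_q$-space. We let $A'$ act on it by translations.
\end{proof}

So the critical exponent $p_{G'}$ of \cite{MS} is exactly $q$, and the critical
exponents of Kazhdan groups are dense in $[2,\infty[$. By the monotonicity theorem of
\cite{MS}, the group $G'$ acts with unbounded orbits on a commutative $L_p$-space for
every $p\geq q$. Together with Corollary \ref{answer}, this gives:

\begin{cor}
Let $0<p<\infty$. All actions of all Kazhdan groups on noncommutative $L_p$-spaces
have bounded orbits if and only if $p=2$.
\end{cor}

Our actions are not proper, as they fix a point under the infinite group $\Lambda$. We
do not know whether an infinite Kazhdan group can act properly on $L_p(\R)$ for some
$p<2$. The method also says nothing about lattices in $Sp(k,1)$.

\begin{thebibliography}{99}

\bibitem{Ald} D. Aldous, Representations for partially exchangeable arrays of random
variables, \emph{J. Multivariate Anal.} 11 (1981), 581--598.

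\bibitem{And} T. Ando, Comparison of norms $|||f(A)-f(B)|||$ and $|||f(|A-B|)|||$,
\emph{Math. Z.} 197 (1988), 403--409.

\bibitem{BFGM} U. Bader, A. Furman, T. Gelander and N. Monod, Property (T) and
rigidity for actions on Banach spaces, \emph{Acta Math.} 198 (2007), 57--105.

\bibitem{BGM} U. Bader, T. Gelander and N. Monod, A fixed point theorem for $L^1$,
\emph{Invent. Math.} 189 (2012), 143--148.

\bibitem{BCL} K. Ball, E. Carlen and E. Lieb, Sharp uniform convexity and smoothness
inequalities for trace norms, \emph{Invent. Math.} 115 (1994), 463--482.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)},
Cambridge University Press, 2008.

\bibitem{BKS} M. S. Birman, L. S. Koplienko and M. Z. Solomjak, Estimates of the
spectrum of a difference of fractional powers of selfadjoint operators, \emph{Izv.
Vyssh. Uchebn. Zaved. Mat.} (1975), no. 3, 3--10.

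\bibitem{Bur} M. Burger, Kazhdan constants for $SL(3,\bZ)$, \emph{J. Reine Angew.
Math.} 413 (1991), 36--67.

\bibitem{Con} A. Connes, Classification of injective factors, \emph{Ann. of Math.} 104
(1976), 73--115.

\bibitem{Cor} Y. de Cornulier, A note on quotients of word hyperbolic groups with
property (T), arXiv preprint, 2005.

\bibitem{CT} Y. de Cornulier and R. Tessera, A characterization of relative Kazhdan
property T for semidirect products with abelian groups, \emph{Ergodic Theory Dynam.
Systems} 31 (2011), 793--805.

\bibitem{Cun} J. Cuntz, Simple $C^*$-algebras generated by isometries, \emph{Comm.
Math. Phys.} 57 (1977), 173--185.

\bibitem{DJ} J. Dymara and T. Januszkiewicz, Cohomology of buildings and their
automorphism groups, \emph{Invent. Math.} 150 (2002), 579--627.

\bibitem{EI} T. Enomoto and M. Izumi, Indecomposable characters of infinite
dimensional groups associated with operator algebras, \emph{J. Math. Soc. Japan} 68
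(2016), 1231--1270.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative
universal lattices, \emph{Invent. Math.} 179 (2010), 303--347.

\bibitem{Jun} M. Junge, Embeddings of non-commutative $L_p$-spaces into
non-commutative $L_1$-spaces, $1<p<2$, \emph{Geom. Funct. Anal.} 10 (2000), 389--406.

\bibitem{MS} A. Marrakchi and M. de la Salle, Isometric actions on $L_p$-spaces:
dependence on the value of $p$, \emph{Compos. Math.} 159 (2023), 1300--1313;
arXiv:2001.02490.

\bibitem{Mim} M. Mimura, Fixed point property for universal lattice on Schatten
classes, \emph{Proc. Amer. Math. Soc.} 141 (2013), 65--81.

\bibitem{NP} A. Naor and Y. Peres, Embeddings of discrete groups and the speed of
random walks, \emph{Int. Math. Res. Not.} (2008), Art. ID rnn076.

\bibitem{Oli} B. Olivier, Kazhdan's property (T) with respect to non-commutative
$L_p$-spaces, \emph{Proc. Amer. Math. Soc.} 140 (2012), 4259--4269.

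\bibitem{Opp} I. Oppenheim, Averaged projections, angles between groups and
strengthening of Banach property (T), \emph{Math. Ann.} 367 (2017), 623--666.

\bibitem{PX} G. Pisier and Q. Xu, Non-commutative $L^p$-spaces, in \emph{Handbook of
the geometry of Banach spaces}, Vol. 2, North-Holland, 2003, 1459--1517.

\bibitem{Ray} Y. Raynaud, On ultrapowers of non commutative $L_p$ spaces, \emph{J.
Operator Theory} 48 (2002), 41--68.

\bibitem{Ri1} \'E. Ricard, H\"older estimates for the noncommutative Mazur maps,
\emph{Arch. Math.} 104 (2015), 37--45.

\bibitem{Ri2} \'E. Ricard, Fractional powers on noncommutative $L_p$ for $p<1$,
\emph{Adv. Math.} 333 (2018), 194--211.

\bibitem{RX} \'E. Ricard and Q. Xu, A noncommutative martingale convexity inequality,
\emph{Ann. Probab.} 44 (2016), 867--882.

\bibitem{Sat} K. Sato, \emph{L\'evy processes and infinitely divisible distributions},
Cambridge University Press, 1999.

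\bibitem{Sch} K. Schmidt, Amenability, Kazhdan's property T, strong ergodicity and
invariant means for ergodic group-actions, \emph{Ergodic Theory Dynam. Systems} 1
(1981), 223--236.

\bibitem{Zim} R. J. Zimmer, On the cohomology of ergodic actions of semisimple Lie
groups and discrete subgroups, \emph{Amer. J. Math.} 103 (1981), 937--951.

\end{thebibliography}

\end{document}
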